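\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Reachable sets in space-time random media]{Large time average of reachable sets in space-time random media: the optimal decorrelation rate and the failure of almost periodic homogenization}
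\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study fronts whose normal velocity is positive and stationary ergodic in space and time. We prove an almost sure shape theorem for the reachable sets, and the homogenization of the level-set equation, under a Dini condition on a local coefficient of dependence in time. The condition holds for all velocities that are periodic in space, and for mixing velocities with logarithmic rates. It is optimal, in the sense that every non-summable rate admits a counterexample. If the mixing is uniform in space, no rate is needed. We also show that homogenization can fail for a velocity that is a uniform limit of space-time periodic functions.
\end{abstract}

\maketitle

\section{Introduction}

We consider the behavior, as $\ep\to0$, of the solution $u^\ep=u^\ep(x,t,\om)$ of the level-set equation
\begin{equation}\label{PDE}
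\begin{cases}
u^\ep_t+a\left(\frac x\ep,\frac t\ep,\om\right)|Du^\ep|=0 &\text{in }\R^n\times(0,\infty),\\
u^\ep=u_0 &\text{on }\R^n\times\{0\}.
\end{cases}
\end{equation}
Here $u_0$ is uniformly continuous, and the velocity $a$ lies between two positive constants and is stationary ergodic in $(x,t)$. The solution is determined by the reachable sets $\cR_t(x,s)$, which consist of the endpoints $\gam(t)$ of the paths with $\gam(s)=x$ and $|\gam'(r)|\le a(\gam(r),r,\om)$. The question is whether $t^{-1}\cR_t(x,0)$ has a deterministic limit.

For convex coercive Hamiltonians that do not depend on time, stationarity and ergodicity are enough for homogenization, by Souganidis \cite{So} and Rezakhanlou and Tarver \cite{RT}. Ishii \cite{Is} treated the almost periodic case. Time dependent Hamiltonians with superlinear growth were handled by Kosygina and Varadhan \cite{KV} and Schwab \cite{Sch}. With linear growth, a path that is late may never make up the delay, and every known result needs a further hypothesis.

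Jing, Souganidis and Tran \cite{JST} proved the convergence of the reachable sets and the homogenization of \eqref{PDE} when $a$ is periodic in space; for $n=1$ see also Li and Lu \cite{LL}. The same authors treated velocities that are periodic in time, as recounted in \cite[Section 1]{ZZ2}. Burago, Ivanov and Novikov \cite{BIN} homogenized the G-equation with a finite range of dependence in time. The closest later work is that of Zhang and Zlato\v s \cite{ZZ1,ZZ2}. They use the uniform mixing coefficient $\phi(r)$ between the half-spaces $\{t\le0\}$ and $\{t\ge r\}$. They obtain almost sure homogenization when $\phi$ decays like a power of $r$, and homogenization in probability when $\phi(r)\to0$. These conditions fail for typical space-periodic media, and also for media driven by independent Markov chains at the lattice sites. For the related problem of a one-dimensional random walk in a dynamic environment, Blondel, Hil\'ario and Teixeira \cite{BHT} proved a law of large numbers when boxes of size $5r$ at distance $r$ decorrelate like $r^{-q}$ with $q>8$.

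Some hypothesis is necessary. Bakhtin and Li \cite{BL} constructed a mixing planar vector field whose integral curves have no asymptotic direction. After a linear change of variables, it gives a velocity for which $t^{-1}\cR_t(0,0)$ diverges. They left open which rates of mixing exclude this behavior.

We determine the critical rate for \eqref{PDE} in all dimensions. Roughly speaking, let $\theta(L)$ be the smallest $\delta$ such that two boxes of size $L$, separated in time by $\delta L$, are independent up to an error $\delta$. One may first condition on information that is invariant under spatial translations. Our results are the following.
\begin{enumerate}
\item If $\sum_k\theta(2^k)<\infty$, then the reachable sets converge and \eqref{PDE} homogenizes almost surely. In the setting of \cite{JST} we have $\theta(L)=1/L$, and under the power law hypothesis of \cite{ZZ2} $\theta$ decays like a power. Thus, for \eqref{PDE}, both results are special cases.
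\item The same conclusion holds if $a$ is absolutely regular in time, with no rate. In particular, $\phi(r)\to0$ implies almost sure convergence.
\item For every monotone rate that is not summable along dyadic scales, there is a medium with that rate which does not homogenize, even in law.
\item Homogenization fails for a velocity that is a uniform limit of periodic functions. Hence periodicity in space cannot be weakened to almost periodicity in \cite{JST}.
\end{enumerate}
The last example is also a scalar equation $x'=a(x,t)$, with $a\ge1$ almost periodic, that has no rotation number. By a theorem of Kwapisz \cite{Kw}, this cannot happen if $a$ is periodic in $t$.

We outline the proof of (1). Joining two optimal paths shows that the conditional mean of the support function of the reachable set is almost superadditive in time. The defect in this inequality also controls the growth of the conditional variance. The two facts together make the normalized variances summable along dyadic scales. This use of second moments goes back to Kesten and Hammersley \cite{Ha}, and summable errors appear in the almost subadditive theorems of de Bruijn and Erd\H os \cite{dBE} and Derriennic \cite{De}. The difficulty here is that the second path starts after a random delay, and a short delay may be very costly. We deal with it by optimizing over the starting time with a linear penalty, which is removed at the end. To pass from support functions to the sets themselves, we concatenate paths as in \cite{JST}, choosing the directions by Blackwell's approachability rule \cite{Bl}.

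The examples in (3) use long thin corridors, as do those of Ziliotto \cite{Zi} and of \cite{BL}. The example in (4) uses barriers that an arbitrarily small perturbation can open or close. We do not treat the noncoercive G-equation, which is covered in \cite{BIN,ZZ2}. Our hypothesis involves gaps smaller than the boxes, so it is not comparable with that of \cite{BHT}.

Section \ref{sec:prelim} contains the assumptions and the statements. We average the support functions in Section \ref{sec:support}, prove the positive results in Section \ref{sec:proofs}, and construct the counterexamples in Section \ref{sec:counter}.

\subsection*{Notations}
We write $\ol B_r(x)$ for a closed ball, $\ol B_r:=\ol B_r(0)$, and $\rho$ for the Hausdorff distance. The symbol $\avg$ stands for the arithmetic mean over the indicated integer points. In Sections \ref{sec:support} and \ref{sec:proofs}, the constants $C$ and those in $O(\cdot)$ depend only on $n$ and the bounds on $a$, unless a subscript indicates a further dependence. We usually omit $\om$.

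\section{Assumptions, preliminaries and main results}\label{sec:prelim}

\subsection*{The setting and assumptions}
Let $(\tau_{(z,k)})_{(z,k)\in\Z^n\times\Z}$ be an ergodic group of measure preserving transformations of a probability space $(\Om,\cF,\bP)$. We always assume the following.
\begin{enumerate}
\item[(A)] The function $a:\R^n\times\R\times\Om\to[\al,\beta]$, where $0<\al\le\beta$, is measurable, is Lipschitz in $(x,t)$ for each $\om$, and satisfies $a(x+z,t+k,\om)=a(x,t,\tau_{(z,k)}\om)$.
\end{enumerate}
For $U\subset\R^{n+1}$, let $\cF(U)$ be the $\sigma$-algebra generated by $a(x,t,\cdot)$, $(x,t)\in U$.

We call a $\sigma$-algebra $\cG\subset\cF$ \emph{admissible} if it is preserved by the time shifts and each of its events is invariant under all the $\tau_{(z,0)}$. The trivial $\sigma$-algebra is admissible. For an admissible $\cG$, the time shift is ergodic on $\cG$, and
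\begin{equation}\label{cond-stat}
\E[f\circ\tau_{(z,k)}\,|\,\cG]=\E[f\,|\,\cG]\circ\tau_{(0,k)}.
\end{equation}
For integers $1\le r\le L$, define the $\cG$-measurable random variable
\[
\kappa(L,r):=\esssup\sum_i\big|\Cov(\mathbf 1_{E_i},f_i\,|\,\cG)\big|.
\]
The supremum is over the partitions of $\Om$ into at most $\lceil L/r\rceil^n$ events $E_i\in\cF([-L,L]^n\times[-L,0])$, and over the $\cF([-L,L]^n\times[r,L])$-measurable functions $f_i:\Om\to[0,1]$. Set
\[
\theta(L):=\E\min_{1\le r\le L}\Big(\frac rL+\kappa(L,r)\Big).
\]
Our main hypothesis is
\begin{enumerate}
\item[(M1)] $\sum_{k\ge0}\theta(2^k)<\infty$ for some admissible $\cG$.
\end{enumerate}
For the alternative hypothesis, let $\cH_t:=\cF(\R^n\times(-\infty,t])$ and $\psi(r):=\esssup_f|\E[f\,|\,\cH_0]-\E f|$, where $f:\Om\to[0,1]$ is $\cF(\R^n\times[r,\infty))$-measurable. Absolute regularity in time is the condition
\begin{enumerate}
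\item[(M2)] $\lim_{r\to\infty}\E\psi(r)=0$.
\end{enumerate}
Since $\psi(r)\le\phi(r)$, it holds whenever $\phi(r)\to0$.

Here are some cases in which (M1) holds. In the setting of \cite{JST} the spatial shifts act trivially, so $\cG=\cF$ is admissible, $\kappa=0$ and $\theta(L)=1/L$. Next let $\cG$ be trivial, and let $\mathsf b(L,r)$ and $\mathsf s(L,r)$ be the usual coefficients of absolute regularity and of strong mixing between the two boxes above. Then
\[
\kappa(L,r)\le\min\{\mathsf b(L,r),\lceil L/r\rceil^n\mathsf s(L,r)\},\qquad \mathsf b(L,r)\le\phi(r).
\]
So (M1) holds if $\mathsf b(L,\lceil L(\log L)^{-q}\rceil)=O((\log L)^{-q})$ for some $q>1$. It also holds if $\mathsf s(L,r)\le C(L/r)^{p}(\log(1+r))^{-q}$ with $p\ge0$ and $q>n+p+1$.

For a concrete example, place independent stationary copies of a two-state Markov chain, with second eigenvalue in $(0,1)$, at the sites of $\Z^n$. Let $a$ interpolate their values multilinearly. Then $\mathsf b(L,r)\le CL^ne^{-cr}$, while $\phi\equiv1$ by the law of large numbers in space.

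\subsection*{The admissible paths and reachable sets}
A Lipschitz path $\gam$ is admissible if $|\gam'(r)|\le a(\gam(r),r)$ for a.e.\ $r$. For $s\le t$, let $\cR_t(x,s)$ be the set of the points $\gam(t)$, where $\gam$ is admissible on $[s,t]$ and $\gam(s)=x$. This set is compact and increases with $t$, and
\[
\ol B_{\al(t-s)}(x)\subset\cR_t(x,s)\subset\ol B_{\beta(t-s)}(x).
\]
By the Arzel\`a--Ascoli theorem, the condition that $\cR_t(x,s)$ meets a given compact set is closed under uniform convergence of $a$ on $\ol B_{\beta(t-s)}(x)\times[s,t]$. It therefore defines an event in the $\sigma$-algebra of this cylinder. As in \cite{JST}, the viscosity solution of \eqref{PDE} is
\begin{equation}\label{rep}
u^\ep(x,t)=\min\{u_0(y):x\in\ep\cR_{t/\ep}(y/\ep,0)\}.
\end{equation}

For a unit vector $e$, we define the support function
\[
h_e(s,t,x):=\max\{e\cdot(y-x):y\in\cR_t(x,s)\},
\]
with the convention that $h_e(s,t,x)=0$ if $t\le s$.

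\begin{lem}\label{lem:h}
Assume {\upshape(A)}. Then
\begin{align}
&0\le h_e(s,t',x)-h_e(s,t,x)\le\beta(t'-t)&&\text{if }t\le t',\label{h-lip}\\
&h_e(s,t,x)\ge h_e(s',t,x')-|x-x'|&&\text{if }s'\ge s+|x-x'|/\al.\label{h-comp}
\end{align}
\end{lem}

\begin{proof}
A path may rest, and its speed is at most $\beta$. This gives \eqref{h-lip}. For \eqref{h-comp} we may assume $s'<t$. Move from $x$ to $x'$ with speed $\al$, rest until time $s'$, and then follow an optimal path.
\end{proof}

\subsection*{Main theorems}

\begin{thm}\label{thm:shape}
Assume {\upshape(A)} and either {\upshape(M1)} or {\upshape(M2)}. There are a compact convex set $D$, with $\ol B_\al\subset D\subset\ol B_\beta$, and an event $\widetilde\Om$ of full probability such that, for all $\om\in\widetilde\Om$ and $M\ge1$,
\[
\lim_{T\to\infty}\ \frac1T\sup_{|x|,|s|\le MT,\ 0\le t\le MT}\rho\big(\cR_{s+t}(x,s),\,x+tD\big)=0.
\]
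\end{thm}

Let $\ol H(p):=\max_{q\in D}p\cdot q$. The solution of $\ol u_t+\ol H(D\ol u)=0$ with initial datum $u_0$ is $\ol u(x,t)=\min_{x-tD}u_0$.

\begin{thm}\label{thm:hom}
Under the assumptions of Theorem \ref{thm:shape}, for all $\om\in\widetilde\Om$ and all uniformly continuous $u_0$, the solutions $u^\ep$ of \eqref{PDE} converge to $\ol u$ locally uniformly in $\R^n\times[0,\infty)$.
\end{thm}

For the negative results take $u_0(x)=x_1$. We say that $a$ \emph{oscillates} if there are deterministic $T_j\to\infty$ and $c_-<c_+$ with the following property. Almost surely, for all large $j$, both
\[
T_j^{-1}h_{e_1}(0,T_j,0)\qquad\text{and}\qquad -u^{1/T_j}(0,1)
\]
are at most $c_-$ if $j$ is odd and at least $c_+$ if $j$ is even. In this case neither $t^{-1}\cR_t(0,0)$ nor $u^\ep(0,1)$ converges, even in law.

\begin{thm}\label{thm:sharp}
Let $n\ge1$.
\begin{enumerate}
\item[\upshape(i)] Let $g:[1,\infty)\to(0,1]$ be nonincreasing with $\sum_kg(2^k)=\infty$. There is an oscillating velocity that satisfies {\upshape(A)} and, for some admissible $\cG$, $\theta(L)\le C(g(L)+L^{-1/2})$.
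\item[\upshape(ii)] There is an oscillating velocity that satisfies {\upshape(A)} and, for the trivial $\cG$, $\theta(L)\le C/\log L$ for $L\ge2$.
\end{enumerate}
\end{thm}

By (i), the summability in (M1) cannot be replaced by any weaker monotone rate. If only the trivial $\cG$ is allowed, then by (ii) the bound $\theta(L)=O((\log L)^{-q})$ guarantees homogenization if and only if $q>1$. We do not claim that the exponent given above for $\mathsf s(L,r)$ is optimal.

\begin{thm}\label{thm:AP}
For every $n\ge1$ there is an oscillating velocity satisfying {\upshape(A)}, each realization of which is a uniform limit of functions that are periodic in all the variables $(x,t)$.
\end{thm}

\section{Large time average of the support functions}\label{sec:support}

In this section we fix $e$, write $h=h_e$ and $h(s,t)=h(s,t,0)$, and prove the following result.

\begin{thm}\label{thm:support}
Assume {\upshape(A)} and either {\upshape(M1)} or {\upshape(M2)}. There is a constant $m=m(e)$ such that, almost surely, for every $M\ge1$,
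\begin{equation}\label{support}
\lim_{k\to\infty}\ \sup_{|x|,|s|\le M2^k}\big|2^{-k}h(s,s+2^k,x)-m\big|=0.
\end{equation}
\end{thm}

\subsection*{Joining two optimal paths}
We assume (M1) until the last subsection. For integers $s\le t$, $z\in\Z^n$ and $c\ge0$, set
\[
\mu(s,t):=\E[h(s,t,z)\,|\,\cG],\qquad \nu(s,t):=\Var(h(s,t,z)\,|\,\cG),\qquad g_c:=\mu-c\nu.
\]
By \eqref{cond-stat}, these quantities do not depend on $z$ and are stationary in time. Fix $k_0\in\N$ with $2^{k_0}\ge2(\beta+1)$. Given $k\ge0$, let
\[
\ell:=2^k,\qquad L:=2^{k+k_0},\qquad \vartheta_k:=\min_{1\le r\le L}\Big(\frac rL+\kappa(L,r)\Big).
\]
Then $\sum_k\E\vartheta_k<\infty$.

\begin{lem}\label{lem:join}
There is $C_1=C_1(n,\al,\beta)\ge1$ with the following property. For each $k$ there is a $\cG$-measurable integer $w\in[0,\ell]$, with $w\le C\ell\vartheta_k$, such that almost surely, for all integers $s\in[-\ell,0]$ and all $0\le c\le c_k:=1/(C_1\ell)$,
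\begin{equation}\label{join}
g_c(s,\ell)\ge g_c(s,0)+g_c(w,\ell)-C\ell\vartheta_k.
\end{equation}
\end{lem}

\begin{proof}
First fix deterministic integers $s\in[-\ell,0]$ and $r\in[1,L]$. Put
\[
w:=\min\{\lceil\sqrt n/\al\rceil r,\ell\},\qquad \kappa:=\kappa(L,r),\qquad \mathcal E:=r+\ell\kappa.
\]
Let $b:=\lceil\beta\ell\rceil\le L/2$. Cover $[-b,b]^n$ by at most $\lceil L/r\rceil^n$ cubes $z+[0,r]^n$ with $z\in\Z^n\cap[-b,b]^n$. Among the cubes that meet $\cR_0(0,s)$, choose the one for which $e\cdot z$ is largest, breaking ties in a fixed order, and call its corner $Y$. Then $Y$ is $\cF([-L,L]^n\times[-L,0])$-measurable, and each $h(w,\ell,z)$ is $\cF([-L,L]^n\times[r,L])$-measurable.

Set $U:=e\cdot Y$, $V:=h(w,\ell,Y)$ and $W:=h(s,\ell)$. All three are $O(\ell)$, and
\begin{equation}\label{UVW}
|U-h(s,0)|\le\sqrt n\,r,\qquad W\ge U+V-\sqrt n\,r.
\end{equation}
The first bound follows from the choice of $Y$. If $w<\ell$, then $Y\in\cR_w(0,s)$, and so $W\ge U+V$. If $w=\ell$, then $V=0$ and $W\ge h(s,0)$. This proves the second bound.

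We apply the definition of $\kappa$ to the partition $\{Y=z\}$, first with the functions $h(w,\ell,z)/(\beta\ell)$ and then with $(e\cdot z+h(w,\ell,z))^2/(C\ell^2)$. This gives
\begin{align*}
\E[V|\cG]&=\mu(w,\ell)+O(\ell\kappa),\\
\E[(U+V)^2|\cG]&=\E[U^2|\cG]+2\E[U|\cG]\mu(w,\ell)+\mu(w,\ell)^2+\nu(w,\ell)+O(\ell^2\kappa).
\end{align*}
Recall that the variances of $X$ and $X'$ differ by at most $4K\E|X-X'|$ if $|X|,|X'|\le K$. Using the first bound in \eqref{UVW}, we find
\[
\Var(U+V|\cG)=\nu(s,0)+\nu(w,\ell)+O(\ell\mathcal E).
\]
Let $\delta:=\mu(s,\ell)-\mu(s,0)-\mu(w,\ell)$, so that $\E[W-U-V|\cG]=\delta+O(\mathcal E)$. The second bound in \eqref{UVW} yields $\delta\ge-C\mathcal E$ and $\E[\,|W-U-V|\,|\cG]\le\delta+C\mathcal E$. Therefore, for a suitable $C_1\ge1$,
\[
\nu(s,\ell)-\nu(s,0)-\nu(w,\ell)\le C_1\ell\delta+C\ell\mathcal E.
\]
For $0\le c\le1/(C_1\ell)$ it follows that
\[
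g_c(s,\ell)-g_c(s,0)-g_c(w,\ell)\ge(1-cC_1\ell)\delta-C\mathcal E\ge-C\mathcal E.
\]
Almost surely this holds for all the finitely many pairs $(s,r)$. We may thus take $r$ to be the smallest minimizer in the definition of $\vartheta_k$, which is $\cG$-measurable. For this choice $\mathcal E\le L\vartheta_k$ and $w\le C\ell\vartheta_k$.
\end{proof}

\subsection*{The penalized means}
We have no bound of order $w$ for $g_c(0,\ell)-g_c(w,\ell)$. To get around this, fix an integer $\Lambda\ge1$ and define
\[
\Psi_c(s,t):=\min_{u\in[s,t]\cap\Z}\{g_c(u,t)+\Lambda(u-s)\},
\]
\[
A_k(t):=2^{-k}\Psi_0(t,t+2^k),\qquad \tilde A_k(t):=2^{-k}\Psi_{c_k}(t,t+2^k).
\]
These are $\cG$-measurable and stationary in $t\in\Z$. They satisfy $-\beta^2\le\tilde A_k\le A_k$ and $0\le A_k\le\beta$. Let $u_k(t)$ be the smallest minimizer for $\Psi_0(t,t+2^k)$. Since $\mu\ge0$,
\begin{equation}\label{uk}
0\le u_k(t)-t\le\beta2^k/\Lambda.
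\end{equation}
Finally, set
\begin{align*}
\Delta_k(t)&:=A_{k+1}(t)-\tfrac12\big(A_k(t)+A_k(t+2^k)\big),\\
X_k(z,t)&:=2^{-k}\big(h(u_k(t),t+2^k,z)-\mu(u_k(t),t+2^k)\big).
\end{align*}

\begin{lem}\label{lem:sum}
We have $\sum_k\E|\Delta_k(0)|<\infty$ and $\sum_k\sup_{z,t}\E X_k(z,t)^2<\infty$.
\end{lem}

\begin{proof}
We claim that, for $\ell=2^k$ and $0\le c\le c_k$,
\begin{equation}\label{super}
\Psi_c(-\ell,\ell)\ge\Psi_c(-\ell,0)+\Psi_c(0,\ell)-C_\Lambda\ell\vartheta_k.
\end{equation}
Let $u$ be a minimizer for the left side. If $u\le0$, we use \eqref{join} with $s=u$, together with
\[
g_c(u,0)+\Lambda(u+\ell)\ge\Psi_c(-\ell,0)\quad\text{and}\quad g_c(w,\ell)\ge\Psi_c(0,\ell)-\Lambda w.
\]
If $u>0$, the left side is at least $\Psi_c(0,\ell)+\Lambda\ell$, and $\Lambda\ell\ge\Psi_c(-\ell,0)$ because $g_c(0,0)=0$. This proves \eqref{super}.

Taking $c=0$ gives $\Delta_k(-\ell)\ge-C_\Lambda\vartheta_k$. Hence $\E|\Delta_k|\le\E A_{k+1}-\E A_k+C_\Lambda\E\vartheta_k$, and the first series converges.

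Next take $c=c_{k+1}=c_k/2$. As a minimum of affine functions, $\Psi_c$ is concave in $c$, so $\Psi_{c_k/2}\ge\frac12(\Psi_0+\Psi_{c_k})$. Thus \eqref{super} implies
\[
\E\tilde A_{k+1}\ge\E\tilde A_k+\tfrac12\E(A_k-\tilde A_k)-C_\Lambda\E\vartheta_k.
\]
Since the $\tilde A_k$ are uniformly bounded, $\sum_k\E(A_k-\tilde A_k)<\infty$. Using $u_k(t)$ as a competitor in $\Psi_{c_k}(t,t+2^k)$, we get
\[
4^{-k}\nu(u_k(t),t+2^k)\le C_1\big(A_k(t)-\tilde A_k(t)\big).
\]
Because $u_k(t)$ is $\cG$-measurable, the left side equals $\E[X_k(z,t)^2|\cG]$. So the second series converges.
\end{proof}

\begin{lem}\label{lem:avg}
There is a constant $m_\Lambda\in[0,\beta]$ such that, almost surely, for every integer $M\ge1$,
\[
\lim_{k\to\infty}\avg_{|t|\le M2^k}|A_k(t)-m_\Lambda|=0\qquad\text{and}\qquad\lim_{k\to\infty}\avg_{|z|,|t|\le M2^k}X_k(z,t)^2=0.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:sum}, the second averages have summable expectations, so they tend to zero almost surely. The same lemma shows that $\E A_k$ has a limit $m_\Lambda$. Iterating the definition of $\Delta_k$, we have, for $j<k$,
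\begin{equation}\label{tree}
A_k(t)=\avg_{0\le i<2^{k-j}}A_j(t+i2^j)+\sum_{l=j}^{k-1}\ \avg_{0\le i<2^{k-l-1}}\Delta_l(t+i2^{l+1}).
\end{equation}

By Lemma \ref{lem:h}, $\mu(s,t)$ is nonincreasing in $s$, and is nondecreasing and $\beta$-Lipschitz in $t$. It follows that
\[
0\le\Psi_0(s,t)-\Psi_0(s+1,t)\le\Lambda\quad\text{and}\quad0\le\Psi_0(s,t+1)-\Psi_0(s,t)\le\beta.
\]
Hence $|A_k(t+1)-A_k(t)|\le(\Lambda+\beta)2^{-k}$. Averaging \eqref{tree} over $0\le t<2^j$ then gives
\[
\E\Big|A_k(0)-\avg_{0\le t<2^k}A_j(t)\Big|\le(\Lambda+\beta)2^{j-k}+\sum_{l\ge j}\E|\Delta_l|.
\]
We let $k\to\infty$, using the ergodic theorem on $\cG$, and then $j\to\infty$. This shows that $A_k(0)\to m_\Lambda$ in $L^1$.

Consequently the stationary sequences $Z_j(t):=|A_j(t)-m_\Lambda|+\sum_{l\ge j}|\Delta_l(t)|$ satisfy $\E Z_j\to0$. By \eqref{tree},
\[
\avg_{|t|\le M2^k}|A_k(t)-m_\Lambda|\le2\avg_{|t|\le(M+1)2^k}Z_j(t).
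\]
As $k\to\infty$, the right side tends almost surely to $2\E Z_j$. Letting $j\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:support} under {\upshape(M1)}]
We now show the dependence on $\Lambda$ by a superscript. The constants $m_\Lambda$ are nondecreasing in $\Lambda$; let $m$ be their limit. Given $\eta\in(0,1)$, choose $\Lambda$ with $\beta/\Lambda\le\eta$ and $m-m_\Lambda\le\eta$.

Let $\ell=2^k$ and $u=u_k^{2\Lambda}(t)$. Using $u$ as a competitor for $A_k^\Lambda(t)$ gives $\Lambda(u-t)/\ell\le A_k^{2\Lambda}(t)-A_k^\Lambda(t)$. Since $\mu(u,t+\ell)=\ell A_k^{2\Lambda}(t)-2\Lambda(u-t)$, we obtain
\[
2A_k^\Lambda(t)-A_k^{2\Lambda}(t)\le\ell^{-1}\mu(u,t+\ell)\le A_k^{2\Lambda}(t).
\]
Call $(z,t)\in\Z^{n+1}$ good if $|A_k^\Lambda(t)-m_\Lambda|$, $|A_k^{2\Lambda}(t)-m_{2\Lambda}|$ and $|X_k^{2\Lambda}(z,t)|$ are all at most $\eta$. At a good point, the last display and \eqref{uk} give
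\[
t\le u\le t+\eta\ell\qquad\text{and}\qquad|\ell^{-1}h(u,t+\ell,z)-m|\le6\eta.
\]

By Lemma \ref{lem:avg}, almost surely and for every $M'$, the proportion of good points in $\{|z|,|t|\le M'\ell\}$ tends to one. So, for large $k$ and all $|x|,|s|\le M\ell$, both cylinders
\[
\ol B_{\al\eta\ell}(x)\times[s+\eta\ell,s+2\eta\ell]\quad\text{and}\quad\ol B_{\al\eta\ell}(x)\times[s-3\eta\ell,s-2\eta\ell]
\]
contain good points. For a good point $(z,t)$ in the first, Lemma \ref{lem:h} gives
\[
h(s,s+\ell,x)\ge h(u,t+\ell,z)-(\al+2\beta)\eta\ell.
\]
For a good point in the second we have $u\le s-\eta\ell$, and the same lemma gives
\[
h(s,s+\ell,x)\le h(u,t+\ell,z)+(\al+3\beta)\eta\ell.
\]
Thus the upper limit in \eqref{support} is at most $C\eta$. We conclude by letting $\eta\to0$ along a sequence.
\end{proof}

\subsection*{Mixing that is uniform in space}

\begin{proof}[Proof of Theorem \ref{thm:support} under {\upshape(M2)}]
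For integers $r\ge\sqrt n/\al$ and $\ell\ge r$, put $t_j:=j(\ell+r)$ and $\psi_j:=\psi(r)\circ\tau_{(0,t_j)}$.

{\itshape Step 1: Convergence in probability.} Let $m:=\liminf_{T\to\infty}h(0,T)/T$. By Lemma \ref{lem:h}, $m\circ\tau_{(z,k)}\le m$ if $k\ge|z|/\al$. Equality holds almost surely, since the two sides have the same law. These shifts generate $\Z^{n+1}$, so $m$ is almost surely constant.

Let $Y_0:=0$ and $V_j:=h(t_j+r,t_{j+1},Y_j)$. Among the lattice cubes $z+[0,1]^n$ that meet $\cR_{t_{j+1}}(Y_j,t_j+r)$, choose one that maximizes $e\cdot z$, breaking ties in a fixed order, and let $Y_{j+1}$ be its corner. Then $Y_j$ is $\cH_{t_j}$-measurable and belongs to $\cR_{t_j+r}(0,0)$. Hence
\[
h(0,t_N)\ge\sum_{j<N}(V_j-\sqrt n)\qquad\text{and}\qquad\E[V_j|\cH_{t_j}]\ge\E h(0,\ell)-\beta\ell\psi_j.
\]
We apply the strong law for bounded martingale differences and the ergodic theorem, and take expectations. The result is
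\[
(\ell+r)m\ge\E h(0,\ell)-\sqrt n-\beta\ell\,\E\psi(r).
\]
Letting $\ell\to\infty$ and then $r\to\infty$ gives $m\ge\limsup_\ell\E h(0,\ell)/\ell$. Since $h(0,T)/T$ is bounded and has lower limit $m$, it converges to $m$ in $L^1$.

Fix $\ep\in(0,1)$. We claim that
\[
p_\ell:=\bP\Big[\sup_{x\in[0,\ell]^n}|\ell^{-1}h(0,\ell,x)-m|>\ep\Big]\longrightarrow0.
\]
Indeed, let $u=\lceil\eta\ell\rceil$ with $\eta$ small. For large $\ell$, there are at most $C_\eta$ lattice points $z$ such that each $x\in[0,\ell]^n$ is within $\al u$ of one of them. For that point,
\[
h(u,\ell,z)-\al u\le h(0,\ell,x)\le h(-u,\ell,z)+\al u,
\]
and the claim follows by stationarity.

{\itshape Step 2: Counting itineraries.} Given $\lambda>1$, choose $r$ and then $\ell$ so that $p_\ell+\E\psi(r)\le e^{-\lambda}$ and $r\le\ep\ell$. Let $I(z,j)$ be the indicator of the event that
\[
|\ell^{-1}h(t_j+r,t_{j+1},x)-m|>\ep\quad\text{for some }x\in\ell z+[0,\ell]^n.
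\]
It is $\cH_{t_{j+1}}$-measurable, and $\E[I(z,j)|\cH_{t_j}]\le q_j:=p_\ell+\psi_j$.

An itinerary is a sequence $(z_j)_{j_0\le j<j_0+N}$ in $\Z^n$ with $|z_{j+1}-z_j|_\infty\le2\beta+1$. For each itinerary, successive conditioning gives
\[
\E\prod_j\frac{e^{\lambda I(z_j,j)}}{1+e^\lambda q_j}\le1.
\]
At most $(2M'N+1)^{n+1}C_0^N$ itineraries have $|j_0|,|z_{j_0}|\le M'N$, where $C_0=(4\beta+3)^n$. By the Markov inequality and the Borel--Cantelli lemma, almost surely, for every $M'$ and all large $N$, all of them satisfy
\[
\lambda\sum_jI(z_j,j)\le e^\lambda\sum_jq_j+N(1+\log C_0).
\]
By the ergodic theorem, $N^{-1}\sum_jq_j$ converges, uniformly in $|j_0|\le M'N$, to a random variable $\bar q$ with $\E\bar q\le e^{-\lambda}$. The event $\{e^\lambda\bar q\le\sqrt\lambda\}$ has probability at least $1-\lambda^{-1/2}$. If $\lambda$ is large in terms of $\ep$, then on this event $\sum_jI(z_j,j)\le\ep N$ for all these itineraries and all large $N$.

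An admissible path determines an itinerary through its positions at the times $t_j+r$. During $[t_j,t_{j+1}]$ it advances in the direction $e$ by at most $(m+\ep)\ell+\beta r$ if $I(z_j,j)=0$, and by at most $2\beta\ell$ in any case. Now consider the path that rests during each $[t_j,t_j+r]$ and is optimal during each $[t_j+r,t_{j+1}]$. It advances by at least $(m-\ep)\ell$ if $I(z_j,j)=0$, and by a nonnegative amount in any case. The two incomplete blocks at the ends of $[s,s+2^k]$ contribute $O(\ell)$. So, for every $M$, the upper limit in \eqref{support} is at most $C\ep$ with probability at least $1-\lambda^{-1/2}$. We let $\lambda\to\infty$ and then $\ep\to0$.
\end{proof}

\section{The proofs of the main results}\label{sec:proofs}

\subsection*{Large time average of the reachable sets}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Let $\widetilde\Om$ be the event on which \eqref{support} holds for all $e$ in a countable dense subset of the unit sphere. The functions $e\mapsto2^{-k}h_e(s,s+2^k,x)$ are $\beta$-Lipschitz. Hence $m$ extends continuously to the sphere and, on $\widetilde\Om$, for every $M'$,
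\[
\ep_k(M'):=\sup_{|e|=1}\ \sup_{|x|,|s|\le M'2^k}\big|2^{-k}h_e(s,s+2^k,x)-m(e)\big|\longrightarrow0.
\]
As a uniform limit of support functions, $m$ is the support function of a compact convex set $D$, and $\ol B_\al\subset D\subset\ol B_\beta$.

Fix $M$ and $N\ge1$. For large $T$ choose $\ell=2^k\in(T/(2N),T/N]$, and put $\ep:=\ep_k(4MN(1+\beta))$. Let $|x|,|s|\le MT$, $0\le t\le MT$ and $j:=\lfloor t/\ell\rfloor$. All the starting points used below lie in the range covered by $\ep$.

Splitting a path into blocks of duration $\ell$ gives $e\cdot(y-x)\le tm(e)+\ep MT+\beta\ell$ for all $y\in\cR_{s+t}(x,s)$ and all unit $e$. Thus
\begin{equation}\label{outer}
\dist(y,x+tD)\le(\ep M+\beta/N)T.
\end{equation}

Conversely, fix $q\in D$ and let $y_0:=x$. Given $y_i$, put $z_i:=y_i-x-i\ell q$ and choose a unit vector $e$ with $z_i=-|z_i|e$. Let $y_{i+1}$ maximize $e\cdot y$ over $\cR_{s+(i+1)\ell}(y_i,s+i\ell)$. Since $e\cdot q\le m(e)$, we have $e\cdot(z_{i+1}-z_i)\ge-\ep\ell$. Moreover $|z_{i+1}-z_i|\le2\beta\ell$, and so $|z_i|\le2\beta i\ell$. Therefore
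\[
|z_{i+1}|^2\le|z_i|^2+4\beta\ep i\ell^2+4\beta^2\ell^2.
\]
We sum over $i<j$. The point $y_j$ belongs to $\cR_{s+t}(x,s)$, and we find
\begin{equation}\label{inner}
|y_j-x-tq|\le|z_j|+\beta\ell\le\Big(\big(2\beta\ep M^2+4\beta^2M/N\big)^{1/2}+\beta/N\Big)T.
\end{equation}
The theorem follows from \eqref{outer} and \eqref{inner} by letting $T\to\infty$ and then $N\to\infty$.
\end{proof}

\subsection*{The homogenization of the level-set equation}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Fix $\om\in\widetilde\Om$ and $M\ge1$. By Theorem \ref{thm:shape},
\[
\delta_\ep:=\sup_{|y|\le(1+\beta)M,\ 0\le t\le M}\rho\big(\ep\cR_{t/\ep}(y/\ep,0),\,y+tD\big)\longrightarrow0.
\]
For $|x|\le M$ and $0\le t\le M$, let $K_\ep\subset\ol B_{\beta t}(x)$ be the set of competitors $y$ in \eqref{rep}. Every point of $K_\ep$ is within $\delta_\ep$ of $x-tD$.

Conversely, given $q\in D$, let $t':=\max\{t-\delta_\ep/\al,0\}$ and $y:=x-t'q$. If $t'=0$, then $y=x\in K_\ep$. Otherwise, a rescaled admissible path from $y$ comes within $\delta_\ep$ of $x$ at time $t'$, and it can then reach $x$ by time $t$ with speed $\al$. So $y\in K_\ep$ in both cases. Hence $\rho(K_\ep,x-tD)\le\beta\delta_\ep/\al$, and the uniform continuity of $u_0$ finishes the proof.
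\end{proof}

\section{Counterexamples}\label{sec:counter}

Both constructions are one-dimensional. For $n\ge2$ we use $a(x_1,t)$ and let the other spatial shifts act trivially. By comparison, the largest first coordinate of an admissible path solves
\begin{equation}\label{ODE}
x'(t)=a(x(t),t).
\end{equation}
Hence $T^{-1}h_{e_1}(0,T,0)$ and $-u^{1/T}(0,1)$ are the mean speeds $(x(T)-x(0))/T$ of the solutions of \eqref{ODE} with $x(0)=0$ and with $x(T)=0$, respectively. It suffices to estimate these two mean speeds.

\subsection*{Optimality of the rate}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
{\itshape Step 1: The construction.} For $k\ge5$, let $p_k:=g(4^k)$ in case (i) and $p_k:=1/(k\log k)$ in case (ii). In both cases $\sum_kp_k=\infty$. Choose finite sets $I_1,I_2,\dots$ of integers $k\ge5$ such that, with $T_j:=2^{1+\max I_j}$,
\[
\sum_{k\in I_j}p_k\ge j\qquad\text{and}\qquad2^{\min I_{j+1}}\ge2^jT_j.
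\]
For $k\in\bigcup_jI_j$ and $i\in\Z$, let $\xi_{k,i}$ be a Bernoulli variable with mean $p_k2^{-k}$, and let $\zeta_{k,i}$ be uniform on $\Z/2^{k-5}\Z$. All these variables are independent.

Let $v_j:=1$ for odd $j$ and $v_j:=2$ for even $j$. If $k\in I_j$ and $\xi_{k,i}=1$, we call $[i,i+2^k]$ an epoch of generation $j$, and we attach to it the segments
\[
\{(y+v_j(t-i),t):i\le t\le i+2^k\},\qquad y\in\Z,\quad y\equiv\zeta_{k,i}\pmod{2^{k-5}}.
\]
Let $\Sigma_j$ be the union of the segments of generation $j$. Define $a_0:=3/2$,
\[
a_j:=\begin{cases}\min\{a_{j-1},1+\dist(\cdot,\Sigma_j)\}&\text{for odd }j,\\ \max\{a_{j-1},2-\dist(\cdot,\Sigma_j)\}&\text{for even }j,\end{cases}
\qquad a:=\limsup_{j\to\infty}a_j.
\]
These functions are $1$-Lipschitz with values in $[1,2]$, and $a_j=v_j$ on $\Sigma_j$. A segment affects only the points at distance less than $1$ from it.

Spatial shifts act by translating all the $\zeta_{k,i}$, and time shifts act on the index $i$. The time shift is a Bernoulli shift, so (A) holds. The $\sigma$-algebra $\cG_0$ generated by the $\xi_{k,i}$ is admissible.

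Suppose that a segment comes within distance less than $1$ of $[-2L,2L]\times[0,L]$, where $L\ge1$ is an integer. Then its line meets $\{t=0\}$ at an integer of absolute value at most $7L$. Given $\cG_0$, the probability that an epoch of length $2^k$ has such a segment is therefore at most
\[
\pi(k,L):=\min\{1,480L2^{-k}\}.
\]

{\itshape Step 2: The dependence coefficient.} The restriction of $a$ to $\{t\le0\}$ is a function of the variables with $i\le0$. Let $a'$ be built from the epochs with $i\ge1$ only. It is independent of this restriction, both with and without conditioning on $\cG_0$. Moreover, $a=a'$ on $[-L,L]\times[r,L]$ outside the event $E$ that an epoch with $r-2^k\le i\le0$ has a segment at distance less than $1$ from this box.

In the definition of $\kappa$, evaluate the functions $f_i$ on $a'$ instead of $a$. This makes the covariances vanish, and it changes the sum by at most $2\bP[E|\cG]$. Thus
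\begin{equation}\label{kappa-ex}
\kappa(L,r)\le2\sum_k\ \sum_{r-2^k\le i\le0}\xi_{k,i}\,\pi(k,L)\qquad\text{for }\cG=\cG_0.
\end{equation}
For the trivial $\cG$, $\kappa(L,r)$ is bounded by the expectation of the right side.

In case (i) take $\cG=\cG_0$. Let $r-1$ be the largest length of an epoch that contains $[0,1]$ and is shorter than $L$, and let $r=1$ if there is none. Then only the terms with $2^k\ge L$ remain in \eqref{kappa-ex}. The expected number of epochs of length $2^k$ that contain $[0,1]$ is at most $p_k$. Hence
\[
\theta(L)\le\frac1L+C\sum_kp_k\min\Big\{\frac{2^k}L,\frac L{2^k}\Big\}\le C\big(g(L)+L^{-1/2}\big),
\]
where we used $p_k\le g(L)$ if $4^k\ge L$, and $p_k\le1$ otherwise.

In case (ii) take $\cG$ trivial and $r=\lceil L/\log L\rceil$, with $L$ large. Then $\kappa(L,r)\le2\sum_{2^k\ge r}p_k\pi(k,L)$. In this sum $p_k\le C/(\log L\log\log L)$, while $\sum_{2^k\ge r}\pi(k,L)\le C\log\log L$. So $\theta(L)\le C/\log L$.

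{\itshape Step 3: Oscillation.} Let $Q_j:=[-2T_j,2T_j]\times[0,T_j]$. The probability that a segment of a generation later than $j$ affects $Q_j$ is at most
\[
\sum_{k\ge\min I_{j+1}}3p_k\,\pi(k,T_j)\le C2^{-j}.
\]
A given time belongs to no epoch of generation $j$ with probability at most $\exp(-\sum_{k\in I_j}p_k)\le e^{-j}$. By the Markov inequality and the Borel--Cantelli lemma, the following holds almost surely for all large $j$: $a=a_j$ on $Q_j$, and the epochs of generation $j$ cover $[0,T_j]$ except for a set of measure at most $T_j/8$.

Fix such a $j$ and let $x$ solve \eqref{ODE} with $x(0)=0$ or $x(T_j)=0$. Its graph over $[0,T_j]$ lies in $Q_j$, so it solves $x'=a_j(x,t)$. The segments of generation $j$ solve the same equation, and by uniqueness $x$ cannot cross them. Hence $x(t)-v_jt$, which is monotone and $1$-Lipschitz, changes by at most $2^k/32$ during an epoch of generation $j$ and length $2^k$.

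Among the epochs of generation $j$ that meet $[0,T_j]$, select a subfamily with the same union that covers each point at most twice. These epochs lie in an interval of length $2T_j$, so their total length is at most $4T_j$. Therefore
\[
|x(T_j)-x(0)-v_jT_j|\le\frac{T_j}8+\frac{4T_j}{32}=\frac{T_j}4.
\]
Thus $a$ oscillates with $c_-=5/4$ and $c_+=7/4$.
\end{proof}

\subsection*{An almost periodic velocity that does not homogenize}
We call a Lipschitz function $f:\R^2\to\R$ periodic if it is $N\Z^2$-periodic for some integer $N\ge1$. We use the following classical facts about the rotation number $\rot(f)$ of $x'=f(x,t)$; see \cite[Section 11.1]{KH}.
\begin{itemize}
\item There is $C_f$ such that every solution satisfies $|x(t)-x(s)-\rot(f)(t-s)|\le C_f$.
\item The rotation number is nondecreasing in $f$, and $c\mapsto\rot(f+c)$ is continuous.
\item If $\rot(f)$ is rational, some solution satisfies $\varphi(t+P)=\varphi(t)+Q$, with $P,Q\in N\Z$, $P>0$ and $Q/P=\rot(f)$.
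\end{itemize}

Suppose that perturbations of size $\eta$ can make a medium either slow or fast. The next lemma makes it slow almost everywhere, while preserving this sensitivity at an arbitrarily smaller size $\eta'$.

\begin{lem}\label{lem:gate}
Let $f$ be periodic with $|f_x|\le A$ and $|f_t+ff_x|\le B$ a.e., and let $\lambda>0$ satisfy $A+\lambda\le1$. Suppose that $\eta>0$ and
\[
\rot(f-\eta)\le v^-<v^+\le\rot(f+\eta),
\]
with $v^+$ rational. For any $\eta'\in(0,\eta]$, $\ep>0$ and $T>0$, there is a periodic $\tilde f$ such that:
\begin{enumerate}
\item[\upshape(a)] $\|\tilde f-f\|_\infty\le5\eta/\lambda$, and a.e.\ $|\tilde f_x|\le A+\lambda$ and $|\tilde f_t+\tilde f\tilde f_x|\le B+8\eta/\lambda^2$;
\item[\upshape(b)] $\rot(\tilde f)\le v^-+\ep$ and $\rot(\tilde f+\eta')\ge v^+$;
\item[\upshape(c)] $\tilde f\le f-2\eta$ on $(z,i)+[-3T,3T]\times[0,T]$ for all $(z,i)\in\Z^2$ outside a periodic set of density at most $\ep$.
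\end{enumerate}
\end{lem}

\begin{proof}
Choose $c\in[-\eta,\eta]$ with $\rot(f+c)=v^+$, and a solution of $\varphi'=f(\varphi,t)+c$ with $\varphi(t+P)=\varphi(t)+Q$ as above. For a large multiple $S$ of the period of $f$, set $K:=5\eta/\lambda$ and
\[
d(x,t):=\dist(x-\varphi(t),S\Z),\qquad F:=\varphi'(t)-\eta'-(A+\lambda)d,\qquad\tilde f:=\max\{f-K,F\}.
\]
The function $\tilde f$ has the periods $(S,0)$ and $(Q,P)$, so it is $SP\Z^2$-periodic. Since $|\varphi'(t)-f(x,t)|\le\eta+Ad$, we have
\begin{equation}\label{Fbound}
F\le f+\eta-\lambda d\qquad\text{and}\qquad f-K\le\varphi'+\eta+Ad-K.
\end{equation}
It follows that $\|\tilde f-f\|_\infty\le K$ and
\begin{equation}\label{zones}
\tilde f\le f-2\eta\ \text{ where }d\ge3\eta/\lambda,\qquad\tilde f\le\varphi'-\eta'\ \text{ where }d\le3\eta/\lambda.
\end{equation}

The bound on $\tilde f_x$ in (a) is clear. For the last bound, we first check that $|\varphi''|\le B+\eta$. Let $f^\delta$ be a mollification of $f$ at scale $\delta$. Since $f$ is Lipschitz, $f^\delta_t+ff^\delta_x$ differs from the mollification of $f_t+ff_x$ by $O(\delta)$. Hence $|\frac{d}{dt}f^\delta(\varphi(t),t)|\le B+\eta A+O(\delta)$, and we let $\delta\to0$.

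Next, since $d_t=-\varphi'd_x$,
\[
F_t+FF_x=\varphi''+(A+\lambda)d_x\,(\varphi'-F)\quad\text{a.e.}
\]
Where $F\ge f-K$, \eqref{Fbound} gives $d\le6\eta/\lambda^2$, so that $0\le\varphi'-F\le\eta+6\eta/\lambda^2$. There we obtain $|F_t+FF_x|\le B+8\eta/\lambda^2$. On the other branch, $|f_t+(f-K)f_x|\le B+K$. This proves (a).

Because $\tilde f(\varphi(t),t)+\eta'\ge\varphi'(t)$, comparison gives $\rot(\tilde f+\eta')\ge v^+$. Now let $x'=\tilde f(x,t)$ and $y:=x-\varphi$. By \eqref{zones}, $y'\le-\eta'$ whenever $y$ lies in one of the intervals $J_l:=[lS-3\eta/\lambda,lS+3\eta/\lambda]$, $l\in\Z$. So each $J_l$ is visited during at most one time interval, of length at most $6\eta/(\lambda\eta')$.

In the rest of the proof, constants do not depend on $S$ or $t$. Since $|y'|\le C$, at most $Ct/S+2$ of the $J_l$ are visited during $[0,t]$. Between the visits we have $x'\le f(x,t)-\eta$ by \eqref{zones}, so $x$ advances by at most $v^-$ times the duration, plus $C_{f-\eta}$. Altogether,
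\[
x(t)-x(0)\le v^-t+C(t/S+1).
\]
Thus $\rot(\tilde f)\le v^-+C/S$, and (b) holds for large $S$.

Finally, by \eqref{zones}, the inequality in (c) can fail only if $d(z,i)\le(3+\|\varphi'\|_\infty)T+3\eta/\lambda$. These points form a periodic set of density at most $C/S$.
\end{proof}

The map $f(x,t)\mapsto-f(-x,t)$ changes the sign of the rotation number and preserves the bounds on the derivatives. It gives a mirror version of the lemma, in which $v^-$ is rational, $\rot(\tilde f)\ge v^+-\ep$, $\rot(\tilde f-\eta')\le v^-$, and the inequality in (c) is $\tilde f\ge f+2\eta$.

\begin{proof}[Proof of Theorem \ref{thm:AP}]
For $j\ge0$, set
\[
\lambda_j:=2^{-j-1},\qquad\ep_j:=2^{-j}/200,\qquad\eta_0:=1/20,\qquad\eta_{j+1}:=\lambda_{j+1}\eta_j/10.
\]
We construct periodic functions $f_j$, with $|\partial_xf_j|\le1-2^{-j}$, such that
\[
\rot(f_j-\eta_j)\le v_j^-\quad\text{and}\quad\rot(f_j+\eta_j)\ge v_j^+,\qquad\text{where }v_j^\pm:=2\pm\Big(\frac1{20}-\sum_{i<j}\ep_i\Big).
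\]
Note that the $v_j^\pm$ are rational, $v_j^-\le1.96$ and $v_j^+\ge2.04$. Start with $f_0:=2$. Given $f_j$, choose $T_j\ge j+1$ with $T_j\ge100\,C_{f_j\pm\eta_j}$. Obtain $f_{j+1}$ from Lemma \ref{lem:gate} if $j$ is odd, and from its mirror version if $j$ is even, with
\[
(\lambda,\eta,\eta',\ep,T)=(\lambda_j,\eta_j,\eta_{j+1},\ep_j,T_j).
\]
Parts (a) and (b) close the induction.

By (a), $\|f_1-f_0\|_\infty\le1/2$ and $\|f_{j+1}-f_j\|_\infty\le\eta_{j-1}/2$ for $j\ge1$. Hence $1\le f_j\le3$ and
\begin{equation}\label{tail}
\sum_{i>j}\|f_{i+1}-f_i\|_\infty\le\eta_j.
\end{equation}
Since $\sum_j\eta_j/\lambda_j^2<\infty$, part (a) also bounds $\partial_tf_j+f_j\partial_xf_j$ uniformly. So the $f_j$ are uniformly Lipschitz.

Choose periods $N_j$ of $f_j$ such that $N_j$ divides $N_{j+1}$. Let $\Om$ be the inverse limit of the groups $(\Z/N_j\Z)^2$, with its Haar measure. The group $\Z^2$ acts on $\Om$ by translations and has a dense image, so the action is ergodic. For $\om=(\om_j)_j\in\Om$, define
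\[
a(x,t,\om):=\lim_{j\to\infty}f_j((x,t)+\om_j).
\]
The limit is uniform, and $a$ satisfies (A).

By (c), \eqref{tail} and the Borel--Cantelli lemma, almost surely and for all large $j$, we have on $[-3T_j,3T_j]\times[0,T_j]$
\[
a\le f_j(\cdot+\om_j)-\eta_j\ \text{ if $j$ is odd},\qquad a\ge f_j(\cdot+\om_j)+\eta_j\ \text{ if $j$ is even}.
\]
The solutions of \eqref{ODE} with $x(0)=0$ or $x(T_j)=0$ stay in this rectangle during $[0,T_j]$. By comparison and the choice of $T_j$, their mean speeds are at most $1.97$ if $j$ is odd and at least $2.03$ if $j$ is even. Hence $a$ oscillates.
\end{proof}

\end{document}
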